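\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vol}{Vol}
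\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Quantum cohomology and Mori contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Mori contraction of a smooth complex projective
variety produces a non-zero eigenvalue of quantum multiplication by
the first Chern class. There is no hypothesis on the dimension, the
type of the contraction, or the singularities of its fibers. It
follows that every negative extremal ray carries a non-zero genus
zero Gromov-Witten invariant, and that for any K\"ahler class the
first transition time of the minimal model program is the least
valuation of an eigenvalue. For the first transition, this extends a
theorem of Gonz\'alez and Woodward from toric manifolds to all
projective manifolds. The proof applies localization to the
equivariant volume of a space of polynomial maps whose bubbles are
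forced to lie in the variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the cone and contraction theorems \cite{KM}, a smooth projective
variety $X$ whose canonical class is not nef has an extremal ray on
which the canonical class is negative. The ray is spanned by a
rational curve and is contracted by a morphism. A problem going back
to Ruan \cite{Ru93} is whether Gromov-Witten theory detects these
curves. Their existence does not settle the matter. The fibers of the
contraction may be singular, the spaces of curves in them may have
excess dimension, and the components of these spaces contribute with
both signs.

For toric orbifolds there is a precise answer. Gonz\'alez and
Woodward \cite{GW} move a generic symplectic class in the direction
of the canonical class. They show that the times at which the variety
undergoes a transition are the valuations of the eigenvalues of
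quantum multiplication by a corrected first Chern class. For
instance, if a line in $\P^{k-1}$ has area $a$, then the transition
occurs at time $a/k$, and the eigenvalues are $k$ times the $k$-th
roots of $q^a$. Their proof rests on a presentation of the quantum
cohomology ring.

In this paper we prove that the first transition is detected in this
way for an arbitrary projective manifold, where no presentation is
available.

\begin{notation}
Let $X$ be a smooth connected complex projective variety of dimension
$n$, and let $c_1=c_1(T_X)$. Curve classes are taken modulo torsion,
and $H^*(X)$ is the even cohomology, graded by complex degree.
\begin{enumerate}
\item {\rm (Quantum multiplication)} For a curve class $\gamma$
define an operator $P_\gamma$ on $H^*(X)$ by the genus zero
invariants
\[ \int_X P_\gamma(\alpha)\,\alpha'
   =\langle c_1,\alpha,\alpha'\rangle_{0,3,\gamma}. \]
It has degree $1-c_1\cdot\gamma$. For a K\"ahler class $\omega$,
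quantum multiplication by $c_1$ is the operator
$c_1\star_\omega=\sum_\gamma q^{\omega\cdot\gamma}P_\gamma$ over the
Novikov field with complex coefficients and real exponents.
\item {\rm (First transition time)} Let $\tau(\omega)\in(0,\infty]$
be the supremum of the numbers $t$ such that $\omega-tc_1$ is
non-negative on all curves.
\item {\rm (Mori contractions)} A {\em Mori contraction} is a
surjective morphism $f:X\to Z$ with connected fibers onto a normal
projective variety, not an isomorphism, such that $c_1$ is $f$-ample.
Let $\Gamma$ be the set of non-zero effective classes contracted by
$f$, and put
\[ c_1\star_f=\sum_{\gamma\in\Gamma\cup\{0\}}P_\gamma . \]
The sum is finite for degree reasons.
\end{enumerate}
\end{notation}

\begin{theorem}\label{main}
{\rm (Non-vanishing for Mori contractions)} For every Mori
contraction $f$, the operator $c_1\star_f$ has a non-zero eigenvalue.
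\end{theorem}

\begin{theorem}\label{time}
{\rm (First transition time and quantum spectrum)} For every K\"ahler
class $\omega$, the least $q$-valuation of an eigenvalue of
$c_1\star_\omega$ is $\tau(\omega)$. In particular $K_X$ is nef if
and only if $c_1\star_\omega$ is nilpotent.
\end{theorem}

\begin{corollary}\label{rays}
{\rm (Extremal rays and Gromov-Witten invariants)}
\begin{enumerate}
\item Every $K_X$-negative extremal ray contains a class $\gamma$
with $0<c_1\cdot\gamma\le n+1$ that carries a non-zero genus zero
Gromov-Witten invariant.
\item The cone of curves of a Fano manifold is generated by the
classes with non-zero genus zero invariants. Hence a symplectic
deformation equivalence between two Fano manifolds identifies their
cones of curves and their nef cones.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item {\rm (Earlier cases)} Ruan \cite{Ru93} studied the problem in
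low dimension using Mori's classification; see Wu \cite{Wu1} for
recent computations on threefolds. Koll\'ar \cite{Ko} and Ruan
\cite{Ru99} found non-zero invariants on uniruled varieties, where
curves through a general point are unobstructed. When the contraction
has an explicit model, much finer results are known: see Iritani
\cite{Ir} for blow-ups, Shen-Shoemaker \cite{SS} for standard flips,
Gu-Yu-Yu \cite{GYY} for simple variations of git quotient, and
Charest-Woodward \cite{CW} for Floer theory. Galkin et al \cite{GHI}
discuss the relation between extremal rays and the quantum spectrum.
The point here is that no model of the contraction is needed.
\item {\rm (Later transitions)} After the first transition the
variety is usually singular. We prove nothing about the later
transitions or about multiplicities of eigenvalues, both of which are
treated in the toric case in \cite{GW}.
\item {\rm (Sources of the method)} The idea that quantum cohomology
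should follow from localization on a space of holomorphic discs is
Givental's \cite{Gi94}. The factor $m^{-c_1}$ contributed by jets of
order $m$ goes back to Green-Griffiths \cite{GG}, see also Demailly
\cite{De}. Dong et al \cite{DGG} use it to produce rational curves in
characteristic zero. The finite-dimensional models of arc spaces are
those of Grinberg-Kazhdan \cite{GK} and Drinfeld \cite{Dr}. A
dimension count like the one in Proposition \ref{descendant} is used
for curves through a general point by Wu \cite{Wu2} and in the work
cited there. The final integrality argument is of a kind familiar
from the theory of $E$-functions \cite{An}.
\end{enumerate}
\end{remark}

We outline the proof. Fix a positive-dimensional fiber of $f$ and an
irreducible component $F$ of it of maximal dimension. Put $I_0=[F]$,
and for $\gamma\in\Gamma$ put
\begin{equation}\label{Igamma}
I_\gamma=\ev_{2*}\left(\frac{\ev_1^*[F]}{-1-\psi_2}\cap
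[\Mb_{0,2}(X,\gamma)]^{\rm vir}\right)\in H^*(X).
\end{equation}
In Section \ref{space} we define a variety of polynomial maps to
projective space whose $m$-jet at the origin lies in $X$ and is
centered on $F$. Its equivariant volume is a non-negative,
non-decreasing function of the K\"ahler parameter. Auxiliary
variables of negative weight force all bubbles to lie in $X$. Near
each fixed locus the variety is smooth over a product of a model at
$0$ and a model at $\infty$ (Section \ref{models}). As $m\to\infty$,
the contribution of the model at $0$ tends to \eqref{Igamma},
uniformly in $\gamma$ (Sections \ref{arcs} and \ref{estimates}). If
only finitely many such contributions were non-zero, the limiting
volume could not be non-negative and monotone. A bound on the
denominators of the $I_\gamma$ then gives a non-zero eigenvalue
(Section \ref{proofs}).

\begin{example} {\rm (Blow-up of a point on a surface)} Let $F$ be
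the exceptional curve, of area $a$ small. Then $\tau(\omega)=a$. For
$\gamma=[F]$ one has $I_\gamma=[F]+[{\rm pt}]$, and the only non-zero
eigenvalue of $c_1\star_f$ is $-1$. Correspondingly $c_1\star_\omega$
has an eigenvalue with leading term $-q^a$. So the eigenvalue in
Theorem \ref{main} need not be positive, although it is found by a
positivity argument.
\end{example}

\section{A space of polynomial maps and its volume}\label{space}

\begin{notation}\label{setup}
\begin{enumerate}
\item {\rm (Embedding)} Choose an ample line bundle $H$ on $Z$ with
$c_1+f^*H$ ample, and a very ample multiple $L$ of the latter, so that
$\theta L=c_1+f^*H$ with $\theta>0$. For a non-zero effective class,
\begin{equation}\label{gap}
c_1\cdot\gamma=\theta L\cdot\gamma\quad(\gamma\in\Gamma),\qquad
c_1\cdot\gamma\le\theta L\cdot\gamma-1\quad(\gamma\notin\Gamma).
\end{equation}
Embed $X\subset\P(V)$ by $L$, with codimension $c\ge1$. Let
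$\hat F\subset\hat X\subset V$ be the affine cones. We often write
$x$ both for a point of $X$ and for a vector spanning it.
\item {\rm (Equations)} Let $\sigma:V\to W$ be a homogeneous
polynomial map of degree $d\ge2$ whose components generate the ideal
sheaf of $X$. Put $v=\dim V$ and $w=\dim W$. With $N$ the normal
bundle of $X$, there are exact sequences of bundles
\[ 0\to\hat T\to V\otimes L\to N\to0,\qquad
   0\to N\xrightarrow{d\sigma}W\otimes L^d\to Q\to0 . \]
Here $\hat T$ is an extension of $T_X$ by $\cO_X$.
\item {\rm (Negative variables)} Choose $\delta\ge1$ with
$T_X\otimes L^\delta$ globally generated, and put $e=d+\delta$. Let
$U$ be the space of homogeneous polynomial maps $V\to W$ of degree
$e$. Evaluation is a surjection $U\otimes L^{-\delta}\to W\otimes
L^d$. Let $E_0$ be its kernel and $E$ the preimage of $N$. The
bundles $E^\vee\otimes L^{-\delta}$ and $N$ are globally generated.
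So is $E_0\otimes L^{\delta+1}$, since the syzygies among the
monomials of degree $e$ are generated by linear ones. Hence
\begin{equation}\label{nef}
E^\vee\otimes\hat T\ \text{ and }\ \Sym^2E^\vee\otimes E\
\text{ are nef.}
\end{equation}
\item {\rm (Constants)} Fix a norm on $H^*(X)$. A large integer $A$,
depending only on the data above, is fixed in Lemma \ref{infinity}.
The letter $C$ denotes constants depending only on these data and
on $A$.
\end{enumerate}
\end{notation}

\begin{notation} {\rm (Equivariant multiplicities)} For a bundle $G$
on $X$ and $j\neq0$, write $Gz^j$ for $G$ with circle weight $j$. Its
Euler class, with the equivariant parameter set to $1$, is denoted
$e_j(G)$. Let $\cT$ be a sum of such bundles, and let $S$ be an
invariant pure-dimensional analytic cycle defined near the zero
section. Denote by $[S]\in H^*(X)$ its equivariant class, again with
parameter $1$, and put
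\[ \eps(S)=[S]/\Eul(\cT). \]
This is the equivariant Segre class of the fixed locus in $S$; see
\cite[Chapter 4]{Fu} and \cite{Br}. It is independent of the
embedding. It does not change if $S$ is replaced by its normal cone
along the zero section, or if a cone is replaced by its limit under a
torus commuting with the circle. Under smooth pull-back with the same
fixed locus, it is divided by the Euler class of the relative tangent
bundle.
\end{notation}

\begin{definition}\label{model} {\rm (Polynomial maps)} Let $m\ge1$
and $0\le k\le m/A$ be integers. Put $D=2m$ and
$D'=d(k+D)-m-ek\ge2m$. Consider triples of polynomials
\[ g\in V[t]_{\le k},\qquad M\in\End(V)[t]_{\le D},\qquad
   r\in U[t]_{\le D'} \]
satisfying
\begin{equation}\label{eq}
M(0)=0,\qquad g(0)\in\hat F,\qquad
\sigma(y)=t^m\,r(g),\quad\text{where } y=(1+M)g .
\end{equation}
Call a triple {\em honest} if $g$, as a form of degree $k$, has no
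zero on $\P^1$. Let $\hat\cX$ be the closure of the set of honest
solutions. Let $\cX$ be the quotient of $\hat\cX\cap\{g\ne0\}$ by the
scaling $(g,M,r)\mapsto(\lambda g,M,\lambda^{-\delta}r)$.
\end{definition}

The variety $\hat\cX$ is irreducible. Indeed, for honest $g$ the map
$r\mapsto r(g)$ is onto $W[t]_{\le ek+D'}$. So the only condition on
$M$ is that $y$ modulo $t^m$ is a jet of $\hat X$ at the smooth point
$g(0)$.

The circle acts on $\cX$. The coefficients of $t^j$ in $g,M,r$ have
weights $j,j,m+j$. The fixed points are of the form $(t^\beta x,0,0)$
with $x\in X$ and $0\le\beta\le k$, and we call $\beta$ the {\em
level}. Let $\eps_\beta\in H^*(X)$ be the equivariant multiplicity of
$\cX$ at level $\beta$, and define
\[ \Vol(a)=\sum_{\beta=0}^k e^{-a\beta}\int_X e^{aL}\eps_\beta . \]

\begin{proposition}\label{positive} {\rm (Positivity of the volume)}
The function $\Vol(a)$ is non-negative and non-decreasing for $a>0$.
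\end{proposition}

\begin{proof}
Let $\lambda$ be the equivariant parameter for scaling. The
coordinates on the ambient affine space have weights $\lambda+j$,
$j$, and $m+j-\delta\lambda$. By localization, $\Vol(a)$ is the sum
of the residues of $e^{a\lambda}R(\lambda)$ at $\lambda=0,-1,\dots,-k$,
where $R$ is the equivariant multiplicity of $\hat\cX$ at the origin.
Degenerating $\hat\cX$ to a union of coordinate subspaces writes $R$
as a positive combination of reciprocals of products of weights.

For such a term and $a>0$, the residue sum is the inverse Laplace
transform along a vertical line slightly to the right of the origin.
Up to a positive constant this is a convolution of the non-negative
functions $e^{-ja}1_{a>0}$ and $e^{(m+j)a/\delta}1_{a<0}$. Hence
$\Vol(a)\ge0$. The derivative of $\Vol$ is obtained by replacing $R$
with $\lambda R$. This is the multiplicity of the divisor cut on
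$\hat\cX$ by a general linear function of $g(0)$, so the same
argument applies.
\end{proof}

Put $\mu=m+\delta\beta$. The linearization of the last equation in
\eqref{eq} at level $\beta$ is
\[ t^{(d-1)\beta}d\sigma_x(\dot g+t^\beta\dot Mx)
   -t^{m+e\beta}\dot r(x). \]
Its image consists of $N_xt^i$ for $(d-1)\beta\le i<m+e\beta$, and of
$Wt^i$ for $m+e\beta\le i\le m+e\beta+D'$. The coefficient of $t^i$
has weight $i-d\beta$. So the moving part of the kernel is a bundle
$N_\beta$ on $X$, with $K$-theory class
\begin{equation}\label{Nbeta}
\sum_{\substack{-\beta\le j\le k-\beta\\ j\ne0}}(V\otimes L)z^j
+\sum_{j=1}^{D}\End(V)z^j+\sum_{j=\mu}^{\mu+D'}E_0z^j
-\sum_{\substack{-\beta\le j<\mu\\ j\ne0}}Nz^j .
\end{equation}

\section{Local models at zero and infinity}\label{models}

\subsection{The model at zero}
Let $Y\subset(V\setminus0)\times U\times\C$ be the closure of
\[ \{(y,r,\rho)\ |\ \sigma(y)=\rho\,r(y),\ \rho\ne0\}. \]
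Near a point of $\hat X\setminus0$, a change of frame in $W$ gives
$\sigma=(\nu,0)$, where $\nu=(\nu_1,\dots,\nu_c)$ is part of a
coordinate system. In this frame $Y$ has equations
\begin{equation}\label{normal}
\nu=\rho\,r(y)_1,\qquad r(y)_2=0 .
\end{equation}
Thus $Y$ is smooth over $\C$. Modulo scaling, its fiber at $\rho=0$
is the total space of $E$, and its subset $\{r=0\}$ is $X\times\C$.

\begin{notation} {\rm (Splittings)} Let $B\to X$ be the affine bundle
whose points $b$ over $x$ consist of the following data:
\begin{itemize}
\item a hyperplane $\ker\ell$ complementary to $x$, with $\ell(x)=1$;
\item complements to $\hat T_x$ in $V$ and to $E_x$ in $U$;
\item a retraction $\pi_b:W\to N_x$;
\item a homogeneous polynomial matrix $\sigma'_b(y):W\to Q_x$, of a
fixed large degree, such that $\sigma'_b(y)\sigma(y)=0$ and
$\sigma'_b(x)$ is the quotient map.
\end{itemize}
The complements split $(y,r)$ into a {\em free part}
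$\zeta\in\hat T_x\oplus E_x$ and a {\em dependent part} $\eta$. Write
$\xi\in\hat T_x$ for the free part of $y$. Near $(x,0)$, the variety
$Y$ is the zero set of
\[ \Phi=\big(\pi_b(\sigma(y)-\rho r(y)),\ \sigma'_b(y)r(y)\big). \]
The function $J=\ell(y)\det(\partial\Phi/\partial\eta)$ is non-zero
at $(x,0,\rho)$. For $r=0$ it is independent of $\rho$ and
homogeneous in $y$, of some degree $d_0\ge2$. We require
$A\ge2d_0+e+1$.
\end{notation}

The constructions below are made in families over $B$, and we work
with germs along the locus where the point of $X$ under consideration
is the image of $b$. This does not change cohomology groups, and we
mostly omit $B$ from the notation.

Let $\cO$ be the Banach algebra of power series in $t$ with
absolutely summable coefficients. Fix $\beta\ge0$, put
$K=2d_0\beta+1$, and let $m\ge K$ and $\kappa\in\C$.

\begin{definition} {\rm (Arcs)} An {\em arc} is a pair
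$(y,r)\in(V\oplus U)\otimes\cO$ close to $(t^\beta x,0)$, taken up to
scaling, with $\Phi(y,r,\kappa t^m)=0$. It is {\em honest} if $y$ has
no zero in the unit disc, {\em centered} if $y(0)\in\hat F$, and {\em
sliced} if $\zeta$ is a polynomial of degree less than $K$. Let
$\cS_\kappa$ be the closure of the set of honest centered sliced
arcs. Let $\cW$ be the closure of the set of those with $r=0$; these
are arcs in $\hat X$.
\end{definition}

By the implicit function theorem, $\zeta$ determines $\eta$ near the
unit circle. So sliced arcs are holomorphic on the disc of radius
$2$, and they form an analytic subset of the space of polynomials
$\zeta$, cut out by the negative Fourier coefficients of $\eta$. The
coefficient of $t^\beta$ in $\xi$ determines a point of $X$ near $x$.
The remaining coefficients exhibit $\cW$ and $\cS_\kappa$ as germs in
the bundles
\[ \cT^{\rm low}=\bigoplus_{\substack{-\beta\le j<K-\beta\\ j\ne0}}
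\hat Tz^j,\qquad
\cT^0=\cT^{\rm low}\oplus\bigoplus_{0\le j<K}Ez^{\mu+j} \]
respectively. Along an arc, $J$ is a unit times a monic polynomial
$\Delta$ of degree $d_0\beta$. The next lemma is Drinfeld's argument
\cite{Dr}.

\begin{lemma}\label{slice} {\rm (Slices)} For every arc there is a
unique sliced arc with the same free part modulo $t\Delta^2$. This
defines a map from arcs to sliced arcs which is locally a product
with a Banach ball. It preserves $y(0)$, $\Delta$, and honesty.
\end{lemma}

\begin{proof}
For small $h$ consider the equation
$\Phi(\zeta+t\Delta^2h,\eta+t\Delta h',\kappa t^m)=0$. Expand, multiply
by $\ell(y)$ times the adjugate of $\partial\Phi/\partial\eta$, and
divide by $t\Delta J$. The result expresses $h'$ as a term linear in
$h$ plus terms of order at least two in $(h,h')$. So there is a
unique small solution $h'$, holomorphic in the data.

The new arc differs from the old one by a small multiple of
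$t\Delta$. Hence $J$ changes by a unit. Since $\ell(y)$ divides
$\Delta$, the vector $y$ changes by an invertible matrix.
Weierstrass division of $\zeta$ by $t\Delta^2$ now gives the sliced
arc, and the quotient is the coordinate on the ball.
\end{proof}

\begin{notation} {\rm (Stable lifts)} By Weierstrass division, any
$y$ near $t^\beta x$ can be written $y=Gg_0$. Here $G$ is an
invertible matrix over $\cO$, $\ell(g_0)$ is monic of degree $\beta$,
and the other components of $g_0$ have degree less than $\beta$. Pull
back along $y\mapsto g_0$ the proper birational map from the graph
space $\Mb_{0,0}(\P(V)\times\P^1,(\beta,1))$ to
$\P(V[t]_{\le\beta})$, see \cite{Gi96}. A point of the pull-back is a
{\em stable lift} $u:\Sigma\to\P(V)$ of $y$, where $\Sigma$ is the
disc with trees of rational curves attached. There is a natural map
$u^*L\to\cO_\Sigma$ sending the coordinates of $u$ to those of $y$.

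Let $\tilde\cS$ be the closure, among arcs with a stable lift, of the
honest centered sliced arcs for all $\kappa$. On $\tilde\cS$ the
function $r$ gives a section of $U\otimes u^*L^{-\delta}$. By density
of honest arcs, $(u,r,\kappa t^m)$ maps $\Sigma$ into $Y$ modulo
scaling. Over the zero section of $\cT^0$ we have $r=0$, so $u$ maps
into $X$. Its bubble tree has an effective class $\gamma$ with
$L\cdot\gamma=\beta$. This class is locally constant, so we obtain
decompositions of cycles
\[ \cS_\kappa=\sum_\gamma\cS_{\kappa,\gamma},\qquad
   \cW=\sum_\gamma\cW_\gamma . \]
\end{notation}

\subsection{The model at infinity}
Put $s=1/t$ and choose a basis of $\ker\ell$. For $l\ge0$ let
$\cT^\infty_l$ be the space of triples $(\tilde g,\tilde M,\tilde r)$
of polynomials in $s$ of the following form. The vector
$\tilde g=\tilde p\,x+(\tilde g_1,\dots,\tilde g_{v-1})$ has
$\tilde p$ monic of degree $l$ and $\deg\tilde g_i<l$. The
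polynomials $\tilde M$ and $\tilde r$ have degree less than $el$ and
take values in $\End(V)$ and $U/\ell^eW$. Let $\cS^\infty_l$ be the
closure of the set where $\tilde g$ has no zero and
\begin{equation}\label{eqinf}
\sigma(\tilde M\tilde g)\equiv\tilde r(\tilde g)\pmod{\tilde p^{\,e}}.
\end{equation}
On this set the right-hand side is a surjective linear function of
$\tilde r$. So $\cS_l^\infty$ is irreducible of codimension $wel$. It
is invariant under changes of basis of $x$ and $\ker\ell$, and
therefore forms a fiber bundle over $B$.

We give the coefficients of $s^i$ in $\tilde g,\tilde M,\tilde r$ the
weights $l-i$, $D-i$ and $dD-\delta l-i$. For $l\le m/A$, the weights
of $\tilde g$ lie in $[1,l]$ and all others lie in $[m,2dm]$.

\begin{proposition}\label{product} {\rm (Product formula)} Near level
$\beta$ there is a smooth equivariant map
$\cX\to\cS_1\times\cS^\infty_{k-\beta}$. Its relative tangent bundle
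along the fixed locus is the kernel of a surjection
$N_\beta\to\cT^0\oplus\cT^\infty_{k-\beta}$. Consequently
\[ \eps_\beta=[\cS_1]\,[\cS^\infty_{k-\beta}]/\Eul(N_\beta). \]
\end{proposition}

\begin{proof}
Put $l=k-\beta$. After scaling, $\ell(g)=p_0p_\infty$, where $p_0$ is
monic of degree $\beta$ with zeros near $0$, and $p_\infty(0)=1$.
Partial fractions give
\[ g=p_0p_\infty(x'+u_0+u_\infty). \]
Here $x'$ is constant with $\ell(x')=1$, and $u_0,u_\infty$ take
values in $\ker\ell$. They have denominators $p_0$ and $p_\infty$,
and vanish at $\infty$ and $0$ respectively. Set
\[ g_0=p_0(x'+u_0),\qquad\tilde g=s^lp_\infty(x+u_\infty). \]
The map $g\mapsto(g_0,\tilde g)$ is a local isomorphism. We have
$g=G_0g_0$ and $s^kg=G_\infty\tilde g$, where
\[ G_0=p_\infty(1+u_\infty\otimes\ell),\qquad
   G_\infty=s^\beta p_0\big(1+(x'-x+u_0)\otimes\ell\big) \]
are invertible on $|t|\le1$ and $|s|\le1$ respectively, and
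$G_0(0)=1$. The first component of the map is the sliced arc of
$(y,r\circ(1+M)^{-1})$. The second is the reduction modulo
$\tilde p^{\,e}$ of
$(\tilde g,\ s^D(1+M)G_\infty,\ s^{D'}r\circ G_\infty)$.
A solution of \eqref{eq} is honest exactly when both images have no
zeros. Let $\cX'$ be the set of solutions mapping into
$\cS=\cS_1\times\cS_l^\infty$. Once $\cX'\to\cS$ is shown to be
smooth, honest solutions are dense in $\cX'$, and so $\cX'=\cX$.

Enlarge $\cX'$ to a space $\cX^\natural$ as follows. Keep $g$, but
allow $(M,r)$ to be given by two unrelated holomorphic solutions, one
on $|t|\le1$ and one on $|s|\le1$, the second with poles of order at
most $(D,D')$ at $\infty$. Absorbing $G_0$ and $G_\infty$ into $(M,r)$
splits $\cX^\natural$ into a product of an inner and an outer space.
On the inner disc the map $(g_0,M')\mapsto(1+M')g_0$, with $M'(0)=0$,
is a split submersion to $V\otimes\cO$, and Lemma \ref{slice}
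applies. On the outer disc the equation says that \eqref{eqinf}
holds and determines the $\ell^eW$-component of $r$. So
$\cX^\natural$ is locally the product of $\cS$ with a Banach ball.

Write $r=r'+\ell^er''$ with $r'(x)=0$ and $r''$ valued in $W$.
Consider the divisor on $\P^1$ defined by $t^{m+1}\Delta^2p_0^e$ on
the inner disc and by $\tilde p^{\,e}$ on the outer disc. Its degree
is $m+1+2d_0\beta+ek\le2m+1$. Hence we may replace $(M,r')$ by
polynomials of degrees at most $(D,D')$ with the same jets along this
divisor. To do so holomorphically, truncate the inner solution and
correct it using a right inverse of the jet map. The equation then
determines a polynomial $r''$ of degree at most $D'$. The inner arc
changes by a multiple of $t\Delta^2$, so the image in $\cS$ is
unchanged. We obtain a holomorphic retraction $\varrho$ of
$\cX^\natural$ onto $\cX'$ over $\cS$.

Let $\Pi$ be the fiberwise derivative of $\varrho$ at a fixed point.
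The map $\Pi\varrho+(1-\Pi)({\rm id}-\varrho)$ is a fiberwise change
of coordinates conjugating $\varrho$ to $\Pi$. So $\cX'$ is locally
the product of $\cS$ with the image of $\Pi$. The same construction
applied to the linearized equation shows that
$N_\beta\to\cT^0\oplus\cT_l^\infty$ is onto, with kernel the image
of $\Pi$.
\end{proof}

\section{Arcs and descendant invariants}\label{arcs}

This section concerns the cycles $\cW_\gamma$, which do not involve
$m$. For an effective class $\gamma$ with $L\cdot\gamma=\beta$, put
\[ I'_\gamma=\frac{[\cW_\gamma]}{\prod_{j=1}^\beta e_{-j}(\hat T)}
   =\eps(\cW_\gamma)\prod_{j=1}^{K-\beta-1}e_j(\hat T). \]

\begin{lemma}\label{count} {\rm (Dimension count)} Let $y$ be a
sliced arc in $\hat X$ with a stable lift of class $\gamma$. Write
$y=\varphi\bar y$, where $\varphi$ is a polynomial vanishing at the
bubble points and $\bar y$ has no zero. Let $\gamma'$ be $\gamma$
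minus the classes of the bubble trees. Then the free parts of the
elements of $\varphi\cdot H^0(\bar y^*\hat T)$ form a submodule
$\mathcal L\subset\hat T_x\otimes\cO$ of colength
$(n+1)\beta-c_1\cdot\gamma'$. Polynomials of degree less than $K$
surject onto $(\hat T_x\otimes\cO)/t\varphi\mathcal L$.
\end{lemma}

\begin{proof}
The determinant of the projection $\hat T\to\hat T_x\otimes L$ is a
section of $K_X\otimes L^{n+1}$ that does not vanish at $x$. So it
has $(n+1)L\cdot\gamma'-c_1\cdot\gamma'$ zeros along $\bar y$. Since
$\deg\varphi=\beta-L\cdot\gamma'$, the colength is as stated. By
Cramer's rule $\mathcal L$ contains all multiples of
$\varphi J(\bar y)$. As $J(y)=\varphi^{d_0}J(\bar y)$, the module
$t\varphi\mathcal L$ contains all multiples of $t\Delta^2$, which has
degree $K$.
\end{proof}

In particular, honest sliced arcs in $\hat X$ of class $\gamma$ form
a manifold on which evaluation at $0$ is a submersion. The
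codimension of $\cW_\gamma$ in $\cT^{\rm low}$ is
\begin{equation}\label{codim}
n_\gamma=\codim F+(n+1)\beta-c_1\cdot\gamma .
\end{equation}

\begin{proposition}\label{descendant} {\rm (Arcs compute descendants)}
For $\gamma\in\Gamma\cup\{0\}$ we have $I'_\gamma=I_\gamma$.
\end{proposition}

\begin{proof}
The case $\gamma=0$ is clear, so let $\gamma\in\Gamma$. Let
$\mathcal Y$ be the set of $y\in V\otimes\cO$ near $t^\beta x$, up to
scale, such that $\xi$ is a polynomial of degree less than $K$ and
$\pi_b\sigma(y)$ is a polynomial of degree less than
$K'=K+(d-1)\beta$. By the implicit function theorem $\mathcal Y$ is a
manifold with tangent space $V[t]_{<K}/\C t^\beta x$, and
$y\mapsto g_0$ is a submersion on it. So the stack $\mathcal G$ of
stable lifts, with one marking lying over $t=0$, is smooth. It is
proper over $\mathcal Y$. Its fixed locus is $\Mb_{0,2}(\P(V),\beta)$,
the second marking being the node at which the tree is attached. The
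normal bundle has Euler class
\[ (-1-\psi_2)\prod_{j=1}^{K-\beta-1}\ev_2^*e_j(V\otimes L). \]

Let $\mathcal M\subset\mathcal G$ be the closed substack where $u$
maps to $X$ with class $\gamma$. Its ideal is generated by the
components of $\sigma(u)$. Modulo the square of this ideal,
$\sigma(u)$ takes values in $u^*N\subset W\otimes u^*L^d$. Hence the
normal cone of $\mathcal M$ embeds in
\[ \mathcal N=\ker\big(H^0(\Sigma,u^*N)\xrightarrow{\pi_b}
   N_x\otimes(\cO/\C[t]_{<K'})\big). \]
Since $N$ is globally generated, $H^1(\Sigma,u^*N)=0$ and the
displayed map is onto near the fixed locus. So $\mathcal N$ is a
vector bundle. Intersecting the cone with its zero section defines a
class $[\mathcal M]^{\rm vir}$ in equivariant Borel-Moore homology.

On the fixed locus, the moving part of $\mathcal N$ is
$\bigoplus_{j=1}^{K-\beta-1}Nz^j$. The fixed part is the space of
sections of $u^*N$ on the bubble tree, which is the bundle defining
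the virtual class of $\Mb_{0,2}(X,\gamma)$ inside
$\Mb_{0,2}(\P(V),\beta)$, see \cite{KKP}. Localization \cite{GP}
therefore shows that the push-forward of
$\ev_1^![F]\cap[\mathcal M]^{\rm vir}$ to $\cT^{\rm low}$ has class
$I_\gamma\prod_{j=1}^\beta e_{-j}(\hat T)$. It has codimension
$n_\gamma$.

It remains to identify this push-forward with $\cW_\gamma$. On the
honest locus $\mathcal M$ is smooth of the expected dimension and
$\ev_1$ is a submersion. So it suffices to show that the remaining
points of $\ev_1^{-1}(F)$ have image of codimension greater than
$n_\gamma$. Stratify this image so that along each stratum the bubble
points vary holomorphically and the bubble classes $\gamma_i$ are
constant. All $\gamma_i$ lie in $\Gamma$, because $u$ maps into the
preimage of an affine open subset of $Z$.

The point $\bar y(0)$ lies in the fiber of $f$ containing $F$, which
has dimension $\dim F$. At a non-zero bubble point, $\bar y$ lies in
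the locus swept out by the trees of class $\gamma_i$. Refining the
strata, we may assume that these values move in smooth subsets of the
respective loci. Tangent vectors that fix the bubble points lie in
$\mathcal L$ and satisfy the resulting linear conditions. By Lemma
\ref{count} the stratum has codimension at least
\[ (n+1)\beta-c_1\cdot\gamma'+\codim F-i_0
   =n_\gamma+\sum_ic_1\cdot\gamma_i-i_0 , \]
where $i_0$ counts the non-zero bubble points for which the trees of
class $\gamma_i$ cover $X$. A covering tree has a free component
through a very general point, so $c_1\cdot\gamma_i\ge2$ for these
indices. For the others $c_1\cdot\gamma_i\ge1$. There is at least one
bubble, so the codimension exceeds $n_\gamma$.
\end{proof}

\begin{lemma}\label{denominators} {\rm (Denominators)} There is an
integer $C_1$ such that
\[ (c_1\cdot\gamma)!\ {\rm lcm}(1,\dots,K)^{C_1}\,I_\gamma \]
is an integral class for every $\gamma\in\Gamma$.
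\end{lemma}

\begin{proof}
We first bound the dimension of the locus in $\cW_\gamma$ fixed by
the $\nu$-th roots of unity. Stratify as above. At a fixed arc the
module $\mathcal L$ is invariant. Away from $t=0$ the group acts
freely on the support of $(\hat T_x\otimes\cO)/\mathcal L$. At $t=0$
this quotient is a sum of at most $n+1$ cyclic modules. So its
invariant part has dimension at least
$((n+1)\beta-c_1\cdot\gamma')/\nu-(n+1)$. The invariant polynomials
$\xi$ form a space of dimension at most $(n+1)(K/\nu+1)$. The
non-zero bubble points form at most $c_1\cdot(\gamma-\gamma')/\nu$
orbits. The fixed locus thus has dimension at most
\[ d(\nu)=\frac{(n+1)(K-\beta)+c_1\cdot\gamma}{\nu}+C . \]

Fix a prime $p$. The coefficients of $t^{\beta+j}$ in $y$, for
$-\beta\le j<K-\beta$ and $j\ne0$, are sections of $Lz^j$. Their
common zero set in $\cW_\gamma$ lies in the zero section. If one of
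them cuts a divisor $S'$ on a subvariety $S$, then
$\eps(S)=\eps(S')/(L+j)$. Cut repeatedly, always choosing on each
component a section that is not identically zero and for which the
valuation ${\rm val}_p(j)$ is least. This writes $\eps(\cW_\gamma)$
as a sum of integral classes divided by products of factors $L+j$.

When a weight divisible by $p^i$ is first used, the current component
is fixed by the $p^i$-th roots of unity. So each product has at most
$d(p^i)$ such factors. Expanding in the nilpotent class $L$ lowers
the valuation by at most $n\lfloor\log_pK\rfloor$. After enlarging
$C$, the class $\eps(\cW_\gamma)$ has valuation at least
$-\sum_{p\le p^i\le K}d(p^i)$. By Legendre's formula, the class
$(c_1\cdot\gamma)!\prod_{j=1}^{K-\beta-1}e_j(\hat T)$ has valuation
at least $\sum_{p\le p^i\le K}(d(p^i)-C)$. Hence
$(c_1\cdot\gamma)!\,I_\gamma$ has valuation at least
$-C_1\lfloor\log_pK\rfloor$ for every $p$.
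\end{proof}

\section{Uniform estimates for the local models}\label{estimates}

The equations of $\cS_1$ involve $t^m$, and B\'ezout's theorem alone
gives bounds that grow with $m$. The negative variables $r$ were
introduced to remove this dependence.

\begin{proposition}\label{rigid} {\rm (Independence of the order of
tangency)} The normal cone $C_\gamma$ of $\cS_{\kappa,\gamma}$ along
the zero section, as a cycle in $\cT^0$, is independent of $\kappa$.
In particular it is independent of $m\ge K$.
\end{proposition}

\begin{proof}
Let $\mathfrak a$ be the ideal of $\{r=0\}$ in $Y$. By
\eqref{normal}, $\partial/\partial\rho$ has local scaling-invariant
lifts to $Y$ with $\dot y\in\mathfrak a$ and
$\dot r\in\mathfrak a^2$. These lifts form a torsor under the sheaf
$\mathcal F$ of invariant vector fields with $\dot\rho=0$,
$\dot y\in\mathfrak a$ and $\dot r\in\mathfrak a^2$. On $X$ the
quotient $\mathcal F/\mathfrak a\mathcal F$ is an extension of
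$E^\vee\otimes\hat T$ by $\Sym^2E^\vee\otimes E$. It is nef by
\eqref{nef}, so it has no $H^1$ on a tree of rational curves.

Take a point of $\tilde\cS$ over the zero section. The fibers of the
universal curve over $\tilde\cS\times\{|t|<3/2\}$ have dimension at
most one. By base change, the first direct image of $u^*\mathcal F$
vanishes over a small Stein neighborhood of our point. Hence
$\partial/\partial\rho$ lifts to a vector field $(\dot y,\dot r)$
along $u$ on the whole curve, locally of the above form. The
component $\dot y$ is a section of $V\otimes u^*L$. The component
$\dot r$ is locally a combination of products of two components of
$r$ with sections of $u^*L^\delta$. So both are holomorphic functions
of $t$.

Let $\cI$ be the ideal on $\tilde\cS$ generated by the fiber
coordinates of $\cT^0$. The coefficients of $r$ lie in $\cI$. By
Cauchy's formula on the unit circle, so do those of $\dot y$ and
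$\dot r$. The field $t^m(\dot y,\dot r)$ is a first order deformation
of the arc with $\dot\kappa=1$. Divide its free part by $t\Delta^2$:
\[ t^m\dot\zeta=t\Delta^2h+\dot\zeta',\qquad\deg\dot\zeta'<K . \]
We have $t\Delta^2\equiv t^K$ modulo $\cI$, and $m\ge K$. So the
remainder of $t^m$ has coefficients in $\cI$, and $\dot\zeta'$ has
coefficients in $\cI^2$.

Now subtract the vertical field with free part $t\Delta^2h$. By
Cramer's rule it is divisible by $t\Delta$, hence by $t\ell(y)$. So
it too deforms $u$, and it fixes $y(0)$. We obtain a first order
deformation of $(u,r,\kappa)$, with fixed domain curve, through
centered sliced arcs. Honest centered sliced arcs form a reduced
space, smooth over $F\times\C$. So this deformation is a vector field
on $\tilde\cS$. It preserves the honest locus, lifts
$\partial/\partial\kappa$, and sends all coordinates of $\cT^0$ into
$\cI^2$.

The flow of this field trivializes $\tilde\cS$ locally over the
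$\kappa$-line, together with the honest locus and the ideal $\cI$.
Hence each fiber $\tilde\cS_\kappa$ maps properly and birationally to
$\cS_\kappa$. Moreover the normal cone of $\cI$ is flat over the
$\kappa$-line, and its fibers are the normal cones in the
$\tilde\cS_\kappa$. The induced flow on this cone covers
$\partial/\partial\kappa$ on $\cT^0\times\C$. So the push-forward of
the cone is the product of a cycle with $\C$. By birational
invariance of normal cones \cite[Section 4.2]{Fu}, that cycle is the
normal cone of $\cS_\kappa$ for every $\kappa$. The argument respects
$\gamma$, and $\cS_0$ does not involve $m$.
\end{proof}

\begin{lemma}\label{zero} {\rm (Estimate at zero)} Let $\gamma$ be
effective with $L\cdot\gamma=\beta\ge1$, and let $m\ge A\beta$. Put
$h_\gamma=(we-c\delta-v)\beta+c_1\cdot\gamma$. Then
\[ |I'_\gamma|\le C^\beta\beta^{-c_1\cdot\gamma},\qquad
\left|\frac{m^{-h_\gamma}[\cS_{1,\gamma}]}
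{\prod_{j=1}^\beta e_{-j}(\hat T)}-I'_\gamma\right|
\le\frac{C^\beta\beta^{-c_1\cdot\gamma}}{m}. \]
\end{lemma}

\begin{proof}
By Proposition \ref{rigid},
$[\cS_{1,\gamma}]=[C_\gamma]=[\cS_{0,\gamma}]$. Over an honest arc of
$\cW_\gamma$, the fiber of $\cS_{0,\gamma}$ consists of the
polynomials that are free parts of sections of
$y^*(E\otimes L^\delta)$. As in Lemma \ref{count}, this is a linear
space of codimension $-c_1(E\otimes L^\delta)\cdot\gamma=h_\gamma$.
These spaces extend to a subbundle on a proper modification of
$\cW_\gamma$, and $[\cS_{0,\gamma}]$ is the push-forward of the Euler
class of the quotient. So it is a polynomial in $m$ with
\begin{equation}\label{leading}
[C_\gamma]=m^{h_\gamma}[\cW_\gamma]+O(m^{h_\gamma-1}).
\end{equation}

To make the error uniform we bound the degree of $C_\gamma$. Since
$C_\gamma$ is independent of $m$, we may use Definition \ref{model}
with $k=\beta$ and $m=A\beta$. Then $\hat\cX$ is a component of a set
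defined by equations of bounded degree in $O(\beta)$ variables, so it
has degree at most $C^\beta$. By Proposition \ref{product}, its
normal cone at level $\beta$ is the preimage of $\sum_\gamma C_\gamma$
under the map $N_\beta\to\cT^0$, which truncates
$(\dot g+t^\beta\dot Mx,\dot r)$ modulo $t^K$. Hence $C_\gamma$ is
pulled back from an algebraic cycle over $X$, of degree at most
$C^\beta$.

Embed $\hat T\subset V\otimes L$ and $E\subset U\otimes L^{-\delta}$,
and degenerate this cycle by scaling the fiber coordinates. The limit
is a sum of coordinate subbundles over subvarieties $X_i\subset X$,
with multiplicities $a_i\ge0$ satisfying $\sum a_i\deg X_i\le C^\beta$.
Note that $|[X_i]|\le C\deg X_i$.

Suppose that such a subbundle has $d_1$ summands from the copies of
$V\otimes L$ and $d_2$ from the copies of $U\otimes L^{-\delta}$. Let
$d_\gamma=\dim\cT^{\rm low}-n_\gamma$, with the dimension taken over
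$X$, and let $d'_\gamma=K\,{\rm rank}(E)-h_\gamma$. The cone
$C_\gamma$ projects into the normal cone of $\cW_\gamma$. Therefore
\[ d_1+\dim X_i\le d_\gamma,\qquad
   d_1+d_2+\dim X_i=d_\gamma+d'_\gamma , \]
and so $d_2\ge d'_\gamma$. The first $d_1$ weights are non-zero
integers, each occurring at most $v$ times, and $d_1=O(\beta)$. Their
product has absolute value at least $C^{-\beta}\beta^{d_1}$. The
other weights are of the form $m+j$ with $0\le j\le C\beta$. So the
contribution to $\eps(C_\gamma)$ has norm at most
\[ a_i\deg(X_i)\,C^\beta\beta^{-d_\gamma}m^{-d'_\gamma}
   (\beta/m)^{d_2-d'_\gamma}. \]

Discard the terms with $d_2>d'_\gamma$. In the remaining terms
replace each factor $m+j-\delta L$ by $m$. The total error is at most
$C^\beta\beta^{-d_\gamma}m^{-d'_\gamma-1}$. What is left is
$m^{-d'_\gamma}$ times a class independent of $m$, of norm at most
$C^\beta\beta^{-d_\gamma}$. By \eqref{leading} this class is
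$\eps(\cW_\gamma)$. Multiplying by the Euler class of the positive
weight part of $\cT^0$ and using \eqref{codim} gives both estimates.
\end{proof}

\begin{lemma}\label{infinity} {\rm (Estimate at infinity)} For
$0\le l\le m/A$ put $\Xi_l=m^{-wel}[\cS_l^\infty]$, and let $\Xi_l^0$
be its component of degree zero. There is $C_0>1$, independent of
$A$, such that $1\le\Xi_l^0\le C_0^l$. If $A\ge4C_0^2$, as we assume
from now on, then $|\Xi_l|\le C\,\Xi_l^0$.
\end{lemma}

\begin{proof}
Adjoin the quotient in \eqref{eqinf} as a new variable. Then
$\cS^\infty_l$ is the projection of a component of a set defined by
equations of bounded degree in $O(l)$ variables. So its degree is at
most exponential in $l$, with a constant independent of $A$. We
degenerate it to coordinate subspaces in a particular order.

For $j\ge1$, multiply $\tilde g_i$ by $1+\varepsilon s^j$ with
$\varepsilon^2=0$, and reduce modulo $\tilde p$. This changes
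$\tilde g$ by a polynomial matrix preserving $\ell$. Composing
$\tilde M$ and $\tilde r$ with the inverse matrix preserves
\eqref{eqinf}. We get a vector field tangent to $\cS_l^\infty$ and
vanishing at the origin. Its linear part is the {\em shift}
$\tilde g_i\mapsto s^j\tilde g_i$ modulo $s^l$, plus a linear field in
$(\tilde M,\tilde r)$.

First pass to the tangent cone, which is invariant under these linear
parts. Next rescale the variable $s$ in the polynomials $\tilde g_i$
only, and take the limit in which the shifts dominate. This limit is
invariant under the shifts alone. Finally degenerate by the torus that
scales each $\tilde g_i$ as a whole and all other coordinates
separately. Each component of the result is invariant under this torus
and under the shifts. So it is a coordinate subspace whose equations
in $\tilde g_i$ have the form $\tilde g_i\equiv0$ modulo $s^{l_i}$.

The class of such a subspace is a product of $wel$ factors $j+\chi$,
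one for each equation. Here $j$ is the circle weight, and $\chi$ lies
in a fixed finite set of characters of the diagonal torus of $GL(V)$.
For the coefficients of $\tilde p$ we have $\chi=0$. The class
$[\cS_l^\infty]$ is obtained by summing and substituting Chern roots.
All weights are at most $2dm$, which gives $\Xi_l^0\le C_0^l$. The
variety $\cS^\infty_l$ contains $\{\tilde M=\tilde r=0\}$, hence so
does some component of the limit. All equations of that component
have weight at least $m$, which gives $\Xi_l^0\ge1$.

If a component has $l_i\le l/2$ for all $i$, then every factor with
$\chi\ne0$ has $j>l/2$. So $\sum|\chi|/j\le C$, and the coefficients
of degree at most $n$ are bounded by $C$ times the constant term.
Every other component has more than $l/2$ factors with
$j\le l\le m/A$. Together these components contribute at most
$C_0^lA^{-l/2}(1+Cl)^n\le C$ to the norm of $\Xi_l$.
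\end{proof}

\section{Non-vanishing via localization}\label{proofs}

Let $I_{(\beta)}$ be the sum of the classes $I_\gamma$ over
$\gamma\in\Gamma\cup\{0\}$ with $L\cdot\gamma=\beta$.

\begin{proposition}\label{infinite} {\rm (Infinitely many non-zero
descendants)} We have $I_{(\beta)}\ne0$ for infinitely many $\beta$.
\end{proposition}

\begin{proof}
For each large $m$, choose $k$ to maximize $C_0^{2l}\,\Xi_l^0$ among
the integers $0\le l\le m/A$. This makes sense because $\Xi_l$
depends only on $l$ and $m$. By Lemma \ref{infinity},
\[ k\ge\tfrac23\lfloor m/A\rfloor,\qquad
   |\Xi_{k-\beta}|\le C\,C_0^{2\beta}\,\Xi_k^0
   \quad(0\le\beta\le k). \]
Thus $k$, $m$ and $D'$ are comparable. From \eqref{Nbeta} and
$vL-c_1(N)=c_1$ we obtain
\[ \Eul(N_0)^{-1}=b_m\,e^{-c_1\log m}\,\Omega_m , \]
where $b_m>0$ and the classes $\Omega_m$ are bounded, with constant
term $1$. The same formula gives
\[ \frac{\Eul(N_0)}{\Eul(N_\beta)}
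=\frac{\prod_{j=k-\beta+1}^k(L+j)^v}{\prod_{j=1}^\beta e_{-j}(\hat T)}
\prod_{j=m}^{\mu-1}\frac{e_j(N)e_j(E_0)}{e_{j+D'+1}(E_0)}
=\frac{m^{(v+c\delta)\beta}\,\Theta_\beta}
{\prod_{j=1}^\beta e_{-j}(\hat T)}, \]
with $\Theta_0=1$ and $|\Theta_\beta|\le C^\beta$.

Fix $a\in\R$ and set
$\Omega_{\beta,m}=\Omega_m\Theta_\beta\,\Xi_{k-\beta}/\Xi_k^0$, so that
$|\Omega_{\beta,m}|\le C^{\beta+1}$. By Proposition \ref{product} and
Lemma \ref{zero},
\begin{multline*}
\frac{\Vol(a+\theta\log m)}{b_m\,m^{wek}\,\Xi_k^0}
=\sum_{\beta=0}^k e^{-a\beta}\int_X
e^{aL+f^*H\log m}\,\Omega_{\beta,m}\\
\cdot\sum_{L\cdot\gamma=\beta}m^{c_1\cdot\gamma-\theta\beta}
\Big(I'_\gamma+O\big(C^\beta\beta^{-c_1\cdot\gamma}/m\big)\Big).
\end{multline*}
The number of effective classes of degree $\beta$ is polynomial in
$\beta$, and
\[ m^{c_1\cdot\gamma-\theta\beta}\beta^{-c_1\cdot\gamma}
   =\beta^{-\theta\beta}(\beta/m)^{\theta\beta-c_1\cdot\gamma}. \]
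By \eqref{gap}, the error terms and the non-zero classes outside
$\Gamma$ together contribute at most a constant, depending on $a$,
times
\[ \frac{(\log m)^n}{m}\sum_{\beta\ge1}
   (Ce^{-a})^\beta\beta^{-\theta\beta}. \]
This tends to zero. For $\gamma\in\Gamma\cup\{0\}$ we have
$I'_\gamma=I_\gamma$ by Proposition \ref{descendant}. This class is
supported in a fiber of $f$, so it is annihilated by $f^*H$.

Suppose that only finitely many $I_{(\beta)}$ are non-zero. Pass to a
subsequence along which the relevant $\Omega_{\beta,m}$ converge. The
normalized volumes then converge to a finite sum
$\sum_\beta e^{-a\beta}R_\beta(a)$ with polynomials $R_\beta$. Since
$I_0=[F]$, the polynomial $R_0$ has degree $\dim F\ge1$. Such a sum is
unbounded as $a\to-\infty$. But by Proposition \ref{positive} it is
non-negative and non-decreasing on all of $\R$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
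Lemma \ref{denominators} and the bound ${\rm lcm}(1,\dots,K)\le C^K$
show that a non-zero class $I_{(\beta)}$ is not too small. So by
Proposition \ref{infinite},
\begin{equation}\label{lower}
|I_{(\beta)}|\ge C^{-\beta}/(\theta\beta)!\qquad
\text{for infinitely many }\beta .
\end{equation}

Define a series of operators by
\[ S(\lambda)\alpha=\alpha+\sum_{\gamma\in\Gamma}
\lambda^{c_1\cdot\gamma}\ev_{2*}\left(\frac{\ev_1^*\alpha}{-1-\psi_2}
\cap[\Mb_{0,2}(X,\gamma)]^{\rm vir}\right). \]
The coefficient of $\lambda^{\theta\beta}$ in $S(\lambda)[F]$ is
$I_{(\beta)}$. Every effective summand of a class in $\Gamma$ lies in
$\Gamma\cup\{0\}$. So the quantum differential equation \cite{Gi96}
restricts to
\[ \Big(c_1-\lambda\frac{d}{d\lambda}\Big)S
=S\circ\sum_{\gamma\in\Gamma\cup\{0\}}\lambda^{c_1\cdot\gamma}P_\gamma .\]
This equation has a regular singularity at $0$ and no other finite
singularity, so $S$ is entire. Let $P=c_1\star_f$, and let $\deg$ be
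the grading operator. Then $\Psi=S\lambda^{-\deg}$ satisfies
\[ \lambda\frac{d\Psi}{d\lambda}=c_1\Psi-\Psi(\lambda P+\deg). \]

Suppose that $P^\nu=0$ for some $\nu\ge2$. Split the filtration by
the kernels of the powers of $P$, and rescale the pieces by successive
powers of $\lambda^{1/\nu}$. In the new frame all coefficients of the
equation are $O(|\lambda|^{1-1/\nu})$ at infinity. Hence $S$ has order
at most $1-1/\nu$. By Cauchy's estimates,
\[ |I_{(\beta)}|\le C^\beta/(\theta\beta)!^{\,\nu/(\nu-1)} , \]
which contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{time}]
If $\tau=\tau(\omega)$ is infinite then $K_X$ is nef. Every $P_\gamma$
then raises degree, and $c_1\star_\omega$ is nilpotent.

Otherwise $\omega-\tau c_1$ is non-negative on the closed cone of
curves and vanishes on a non-zero face. On this face $c_1=\omega/\tau$
is positive. By the contraction theorem \cite[Theorem 3.7]{KM}, there
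is a Mori contraction $f$ that contracts exactly the curves in the
face. Conjugation by $q^{\tau\deg}$ turns $c_1\star_\omega$ into
\[ q^\tau\sum_\gamma q^{(\omega-\tau c_1)\cdot\gamma}P_\gamma . \]
The sum has non-negative valuation, and its constant term is
$c_1\star_f$. So every eigenvalue has valuation at least $\tau$. By
Theorem \ref{main}, some eigenvalue has valuation exactly $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rays}]
Let $f$ contract the given ray. The operator $P_0$ is nilpotent, so by
Theorem \ref{main} we have $P_\gamma\ne0$ for some $\gamma\in\Gamma$.
As $P_\gamma$ has degree $1-c_1\cdot\gamma$, this forces
$c_1\cdot\gamma\le n+1$. On a Fano manifold the negative extremal rays
generate the cone of curves, and classes with non-zero invariants are
effective. The last assertion follows because the algebraic invariants
agree with the symplectic ones \cite{LT}, which are invariant under
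symplectic deformation.
\end{proof}

\end{document}
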